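\documentclass[11pt]{amsart}
\usepackage[a4paper,text={14.5cm,23cm},centering]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\textup{(\arabic*)}}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Set-Up}
\numberwithin{equation}{theorem}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\rat}{\dashrightarrow}
\renewcommand{\le}{\leqslant}
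\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\title{Topological generation of the Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, we show that the Cremona group of rank $n\ge 3$ is an increasing union of proper Zariski closed subgroups, each containing all linear and Jonquières maps.
In particular it has no dense finitely generated subgroup.
\end{abstract}

\maketitle

\section{Introduction}

The Cremona group $\Bir_\kk(\P^n)$ consists of the birational self-maps of the projective $n$-space over a field $\kk$.
In affine coordinates such a map reads
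\[
(x_1,\dots,x_n)\rat (f_1,\dots,f_n),
\]
where the rational functions $f_i$ generate the field $\kk(x_1,\dots,x_n)$.
It is a \emph{Jonquières map} if it preserves the subfield $\kk(x_1,\dots,x_{n-1})$, and it is \emph{tame} if it is a product of linear and Jonquières maps.
For $n=2$ and $\kk$ algebraically closed, Noether's Theorem says that the linear maps and one quadratic involution generate the whole group.
Over a perfect field more generators are needed, and Lamy and Schneider \cite{LS} showed that they can all be taken to be involutions.

The Cremona group also carries a Zariski topology, which goes back to Demazure and Serre: a subset is closed if its preimage in the parameter variety of every algebraic family of birational maps is closed (see \cite{BF}).
So one can look for generators of a \emph{dense} subgroup.
This is a much weaker requirement.
For instance $\Bir_\C(\P^2)$ is topologically generated by finitely many involutions.
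Moreover, by a theorem of Blanc and Zimmermann \cite{BZ}, the conjugates of any non-trivial element generate a dense subgroup of $\Bir_\C(\P^n)$, for every $n$.
Our main result shows that Noether's Theorem has no analogue in higher dimension, even in this weak sense.

\begin{theorem}\label{t:main}
Let $\kk$ be a field of characteristic zero, and $n\ge 3$.
There exists an increasing sequence $(H_g)_{g\ge g_0}$ of subgroups of $\Bir_\kk(\P^n)$ such that:
\begin{enumerate}
\item each $H_g$ is Zariski closed and distinct from $\Bir_\kk(\P^n)$;
\item each $H_g$ contains all tame maps;
\item for each $d$, the maps of degree at most $d$ are all contained in some $H_g$.
\end{enumerate}
\end{theorem}

So the tame group is not dense, and it does not become dense when we add all the maps up to a given degree.
Over $\C$ there is also the finer Euclidean topology of \cite{BF}, for which the plane Cremona group is compactly presented \cite{Zim}.
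Both finiteness properties of the plane are lost in dimension $3$:

\begin{corollary}\label{c:main}
The following are equivalent:
\begin{enumerate}
\item $\Bir_\C(\P^n)$ has a Zariski dense subgroup generated by finitely many involutions;
\item $\Bir_\C(\P^n)$ has a Zariski dense finitely generated subgroup;
\item for the Euclidean topology, some compact subset of $\Bir_\C(\P^n)$ generates a dense subgroup;
\item $n\le 2$.
\end{enumerate}
\end{corollary}

The proof does not use rationality, and gives the following more general statement.

\begin{theorem}\label{t:general}
Let $V$ be a geometrically irreducible smooth projective variety of positive dimension over a field $\kk$ of characteristic zero.
Then $\Bir_\kk(V\times\P^2)$ is the union of an increasing sequence of proper Zariski closed subgroups, and every algebraic family of birational maps is contained in one of them.
\end{theorem}

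For the abstract group, several negative results are known when $n\ge3$.
Hudson and Pan \cite{Hudson,Pan} showed that maps of bounded degree do not generate, by looking at the contracted hypersurfaces.
Blanc, Lamy and Zimmermann \cite[Theorem C]{BLZ} showed that not all maps are tame, and Blanc and Yasinsky \cite{BY} strengthened this for $n=3$.
Lin and Shinder \cite{LinShinder} showed that $\Bir_\Q(\P^3)$ and $\Bir_\C(\P^4)$ are not generated by involutions.
The last three results come from homomorphisms to other groups.
By \cite{BZ} their kernels are dense, so they do not directly provide closed subgroups.
Passing to the closure can indeed create new elements: the tame automorphism group of $\A^3$ is not closed \cite{EP}.

Observe also that Theorem \ref{t:main} asks for more than a control on the degenerations of a word in the generators.
Infinitely many words of unbounded lengths can be dense in a family whose very general member is not a word at all.
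This is how a countable group manages to be dense in $\Bir_\C(\P^2)$.
So the groups $H_g$ must be defined by a condition that can be read on the generic member of any family, without reference to generators.

Here is an outline of the proof.
We call \emph{wall} a fibration whose generic fiber $Z$ is a Del Pezzo surface of degree $1$ and Picard rank $2$.
These are the surfaces behind the Bertini involutions of \cite{LS}, now over the function field of the base.
The canonical class cuts the plane $\Pic(Z)\otimes\Q$ into two halves.
In Section \ref{sec:walls} we show that if the wall is complicated enough, then every fibration by curves of small genus has a well-defined position with respect to it.
This comes from an explicit height inequality.
The group $H_g$ consists of the maps that do not move the standard ruling across any wall of complexity greater than $g$.

To prove that $H_g$ is closed, we have to find a wall crossed by the generic member of a family, knowing that a special member crosses one.
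We factorize the generic member into Sarkisov links, and we take residues of all the fibrations that occur with respect to a valuation.
The links of relative dimension at least $3$ are bounded by Birkar's theorem, but their residues need not be.
In Section \ref{sec:residues} we show that these residues nevertheless cross no complicated wall.
In Section \ref{sec:links} we show that a link of relative dimension $2$ can cross a wall only if it is itself a wall, and we finish the proof.

The special role of Bertini links was exploited for surfaces in \cite{LZ} and for threefolds in \cite{BY}.
The idea of opposing a large covering genus to the boundedness of Fano varieties comes from \cite{BLZ}.
Unlike these papers, we make no use of the relations between Sarkisov links.

\section{Bertini walls}\label{sec:walls}

This section contains the definition of the groups $H_g$, and the proof that they are proper subgroups.
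The main ingredient is Proposition \ref{p:height}.

\subsection{Large fields}

Until \S\ref{sec:proof} the ground field $\kk$ is algebraically closed, uncountable and of characteristic zero, and $n\ge3$ is fixed.
The results that we quote over $\C$ hold over $\kk$ by the Lefschetz principle.
A \emph{function field} is a finitely generated extension of the ground field, and its \emph{dimension} is its transcendence degree.
Subfields always contain the ground field.
We write $F^a$ for an algebraic closure of $F$, and $Y^a$ for the base change to $F^a$ of an $F$-variety $Y$.

Let $\E$ be a function field of dimension $n$.
A \emph{curve fibration} of $\E$ is a subfield $C$ of dimension $n-1$, which we identify with its algebraic closure in $\E$.
Its \emph{genus} is the genus of the curve with function field $\E$ over $C$, and $\deg_C y$ is the degree of $y\in\E$ on this curve.

The \emph{covering genus} of a function field is the least $g$ such that a general point of a model lies on a curve of geometric genus at most $g$.
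Equivalently, some finite extension has a curve fibration of genus at most $g$.
We say that a function field, or a variety, is \emph{$g$-large} if it is of general type and has covering genus greater than $g$.
This property passes to finite extensions, and is not affected by an algebraically closed extension of the ground field.
Recall that on a smooth projective variety, the general member $\ell$ of a covering family of curves of genus $h$ satisfies $K\cdot\ell\le 2h-2$.

\begin{lemma}\label{l:large}
Let $\Gamma\to A$ be a surjective projective morphism of varieties, with irreducible geometric generic fiber $\Gamma_{\bar\eta}$.
\begin{enumerate}
\item\label{large:open} If $\Gamma_{\bar\eta}$ is $g$-large, so are the fibers over a dense open subset of $A$.
\item\label{large:gen} If $A$ is a smooth curve and some component of a closed fiber is $g$-large, so is $\Gamma_{\bar\eta}$.
\end{enumerate}
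\end{lemma}

\begin{proof}
\ref{large:open}.
We can assume that the family is smooth, and that $mK\sim H+N$ on each fiber, with $H$ relatively ample and $N$ effective.
So the fibers are of general type, and a covering family of curves of genus at most $g$ has $H$-degree at most $m(2g-2)$.
Such curves are parametrized by an $A$-scheme of finite type.
If they covered a dense set of fibers, they would cover $\Gamma_{\bar\eta}$.

\ref{large:gen}.
The plurigenera of a component are at most those of the general fiber \cite{Takayama}.
Moreover the limits of a covering family of curves of genus at most $g$ cover the special fiber, and their components have genus at most $g$.
\end{proof}

\subsection{Pencils on a Del Pezzo surface of degree 1}

By a \emph{pencil} on a rational surface we mean a rational map to $\P^1$ with irreducible general member.
The pencil is \emph{rational} if this member is a rational curve.
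We denote by $[P]$ the class of a general member of $P$, and by $P\cdot Q$ the intersection number of two pencils away from their base points.
In particular $P\cdot P=0$.

\begin{lemma}\label{l:pencils}
Let $Z$ be a Del Pezzo surface of degree $1$ over an algebraically closed field.
Let $P_i$ be pencils on $Z$ and $a_i>0$ be such that $\sum a_i[P_i]=-cK_Z$, with $c>0$.
\begin{enumerate}
\item\label{pencils:dom} If $S$ is a smooth projective model of $Z$ on which the $P_i$ have no base points, then $S\rat Z$ is a morphism.
\item\label{pencils:rat} If the $P_i$ are rational, then $\sum_{i,j}a_ia_j\,P_i\cdot P_j\ge 4(\sum a_i)^2$.
In case of equality all the $P_i$ are conic bundles on $Z$.
\end{enumerate}
In particular the class of a rational pencil is never proportional to $K_Z$.
\end{lemma}

\begin{proof}
Let $p\colon W\to Z$ be a sequence of blow-ups resolving the pencils, and let $e_j$ be the total transforms of the exceptional curves.
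On $W$ the divisor $M=\sum a_iP_i$ is nef, and $M\equiv-cp^*K_Z-\sum m_je_j$ with $m_j\ge0$.
Since $M^2=c^2-\sum m_j^2\ge0$, we have $m_j\le c$.

\ref{pencils:dom}.
We can assume that there is a morphism $q\colon W\to S$.
Then
\[
K_W+\tfrac1cM\equiv N:=\sum\bigl(1-\tfrac{m_j}{c}\bigr)e_j\ge0 .
\]
As $M$ is a pull-back from $S$, the divisor $N-K_{W/S}$ is numerically trivial over $S$.
Its push-forward is effective, so $N\ge K_{W/S}$ by the negativity lemma.
Hence $p$ contracts all the curves contracted by $q$, and $p$ factors through $q$.

\ref{pencils:rat}.
By adjunction $b:=2\sum a_i=-K_W\cdot M=c-\sum m_j$.
So
\[
M^2\ge c^2-(c-b)^2=b(2c-b)\ge b^2 .
\]
Equality forces $c=b$, that is, $m_j=0$ for all $j$.
\end{proof}

\subsection{A height inequality}

Let $B$ be a function field of dimension $n-2$, and $Z$ a Del Pezzo surface of degree $1$ over $B$.
A conic bundle on $Z^a$ has seven singular fibers.
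We call \emph{cross-ratio of $Z$} the cross-ratio $\xi\in B^a$ of any four singular fibers of any conic bundle on $Z^a$.
The degree of $\xi$ over $B$ is at most the order of the Weyl group of type $E_8$.
For $y\in B(Z)\setminus B$ we denote by $[y]\in\Pic Z$ the class of the polar divisor of $y$.

The resultant in the next proof plays the role of Sarkisov's divisor $4K+\Delta$ in the theory of conic bundles \cite{Sarkisov}.
It is important that the bound does not depend on the coefficients of the linear combination in the statement.

\begin{proposition}\label{p:height}
For each $D\ge1$ there exists $g=g(D,n)$ with the following property.
Let $y_1,\dots,y_N\in B(Z)\setminus B$ be such that some non-zero combination of the $[y_i]$ with non-negative coefficients is proportional to $K_Z$.
Assume that $B(Z)$ has a curve fibration $C\not\supset B$ of genus at most $D$, with $\deg_Cy_i\le D$ for all $i$.
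Then for each cross-ratio $\xi$ of $Z$, the covering genus of $B(\xi)$ is at most $g$.
\end{proposition}

\begin{proof}
We can write $\sum a_i[y_i]=-cK_Z$ with integers $a_i\ge0$ and $c>0$.
Intersecting with $-K_Z$ gives $\sum a_i\le c$.
We set
\[
y=\prod_i\Bigl(\frac{y_i-s_i}{y_i-t_i}\Bigr)^{a_i}
\]
for general $s_i,t_i\in\kk$.
Then $[y]=-cK_Z$ and $\deg_Cy\le cD$.

\smallskip
\emph{Step 1: two products of logarithmic forms.}
Write $Z^a$ as the blow-up of $p_1,\dots,p_8\in\P^2$, in such a way that $\xi$ is a cross-ratio of the lines joining $p_1$ to $p_2,\dots,p_5$.
Then $y=P/Q$, where $P,Q$ are coprime, of degree $3c$, and of multiplicity $c$ at each $p_i$.
Choose affine coordinates $(u,z)$ such that the lines through $p_1$ are the level sets of $u$, the line at infinity being a general one among them.
Set $u_i=u(p_i)$.
Up to renumbering,
\[
\xi=\frac{(u_2-u_4)(u_3-u_5)}{(u_2-u_3)(u_4-u_5)} .
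\]
The polynomials $P,Q$ have degree $2c$ in $z$.
Let $\alpha_i,\beta_j$ be their roots, which are algebraic over $B(u)$, and let $R(u)$ be their resultant.
We have
\begin{equation}\label{eq:res}
\frac{R}{(PQ)^{2c}}=\prod_{i,j}\frac{\alpha_i-\beta_j}{(z-\alpha_i)(z-\beta_j)}
=\prod_{i,j}\frac{\partial}{\partial z}\log\frac{z-\alpha_i}{z-\beta_j},
\end{equation}
with $4c^2$ factors.

The polynomial $R$ has degree $(3c)^2-c^2=8c^2$, and vanishes to order at least $c^2$ at each of the seven distinct points $u_2,\dots,u_8$.
Remove $c^2$ copies of each of $u_2,\dots,u_5$ from the list of its roots.
There remain $4c^2$ roots, none repeated more than $2c^2$ times, so they can be grouped into pairs of distinct points.
We complete these with $c^2$ copies of the pairs $(u_2,u_3)$ and $(u_4,u_5)$.
Let $\theta\in B^a$ be the product of the leading coefficient of $R$ and of the differences $a-b$ over the $4c^2$ pairs $(a,b)$.
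Then $\theta\neq0$, and $\theta/R$ is the product of the logarithmic derivatives of the functions $(u-a)/(u-b)$.
Together with \eqref{eq:res} this gives an equality of pluricanonical forms relative to $B$:
\begin{equation}\label{eq:omega}
\Omega:=\theta\,\frac{(du\wedge dz)^{\otimes4c^2}}{(PQ)^{2c}}=\bigotimes_{s=1}^{4c^2}\dlog\varphi_s\wedge\dlog\psi_s ,
\end{equation}
where the $\varphi_s,\psi_s$ are algebraic over $B(Z)$.
Using the pairs $(u_2,u_4)$ and $(u_3,u_5)$ instead, we see that $\xi^{c^2}\Omega$ has an expression of the same kind.

\smallskip
\emph{Step 2: their poles.}
Let $d=[B(\xi):B]$.
Choose a smooth projective model $S$ of $B$ on which the coefficients of the minimal polynomial of $\xi$ define a morphism $S\to\P^d$, and let $\Theta$ be the pull-back of a hyperplane.
Choose a smooth projective model $X\to S$ of $B(Z)$ on which $y$ and the fibration $C$ are morphisms, and whose generic fiber $W$ dominates $Z$.
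Let $Y_0,Y_\infty\subset X$ be the divisors of zeros and poles of $y$.
Finally let $X'$ be the normalization of $X$ in a finite extension containing all the functions of Step 1, for $\xi$ and for its conjugates.

We claim that $\Omega$ and $\xi^{c^2}\Omega$ are regular sections of the pull-back to $X'$ of
\[
\Ol_X\bigl(4c^2K_{X/S}+2c(Y_0+Y_\infty)\bigr).
\]
We check this along each prime divisor $G'\subset X'$, with image $G\subset X$.

If $G$ dominates $S$, we can compute on $W^a$.
As in Lemma \ref{l:pencils}, the multiplicities $m_j$ of the linear system spanned by $P$ and $Q$ at the points blown-up by $W^a\to Z^a$ are at most $c$.
So the divisor of $(du\wedge dz)^{\otimes c}/P$ on $W^a$ is $\sum(c-m_j)e_j-Y_0\ge-Y_0$.
The same holds for $Q$ and $Y_\infty$, and the claim follows in this case.

Otherwise, choose local coordinates $b_1,\dots,b_{n-2}$ on $S$ at a general point of the image of $G$, with $b_1$ vanishing on this image.
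For any functions $\varphi,\psi$ the form
\[
\dlog\varphi\wedge\dlog\psi\wedge\dlog b_1\wedge db_2\wedge\dots\wedge db_{n-2}
\]
has at most a simple pole along $G'$.
At the generic point of $G'$, the divisor $K_{X'}+G'$ is the pull-back of $K_X+G$.
Since $\ord_Gb_1\ge1$, the product of this form by $b_1$ is a regular section of the pull-back of $K_X$.
This means that each factor in \eqref{eq:omega} is a regular section of the pull-back of $K_{X/S}$, and proves the claim.

\smallskip
\emph{Step 3: conclusion.}
Let $\ell\subset X$ be a general fiber of $C$, and $\ell'\subset X'$ a curve mapping onto it with degree $e$.
The function $\xi^{c^2}$ is the ratio of the two sections above, so
\[
c^2\deg_{\ell'}\xi\le e\,(4c^2K_{X/S}\cdot\ell+4c\deg_Cy)\le4c^2e\,(K_{X/S}\cdot\ell+D).
\]
This holds for each conjugate of $\xi$, and by Gauss's Lemma the degrees of the $d$ conjugates on $\ell'$ add up to $e\,\Theta\cdot\ell$.
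Since $K_X\cdot\ell\le2D$, we get
\[
\Theta\cdot\ell\le4d\,(3D-K_S\cdot\ell).
\]
The map $\ell\to S$ is not constant, because $C\not\supset B$.
If $-K_S\cdot\ell\le D$, then $\Theta\cdot\ell\le16dD$.
Otherwise $\Theta\cdot\ell\le16d\,(-K_S\cdot\ell)$.
In that case, by the theorem of Miyaoka and Mori \cite[Theorem II.5.8]{Kollar}, each point in the image of $\ell$ lies on a rational curve of $\Theta$-degree at most
\[
2\dim S\cdot\frac{\Theta\cdot\ell}{-K_S\cdot\ell}\le32dn.
\]
In both cases a general point of $S$ lies on a curve $\ell_0$ of genus at most $D$ and of bounded $\Theta$-degree.
The minimal polynomial of $\xi$ defines a curve in $\ell_0\times\P^1$ of bounded degree over both factors.
Its components have bounded genus, and as $\ell_0$ varies they cover a model of $B(\xi)$.
\end{proof}

\subsection{The groups $H_g$}\label{sec:Hg}

Let $\E$ be a function field of dimension $n$.
A \emph{$g$-wall} of $\E$ is a pair $(B,Z)$ where:
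\begin{itemize}
\item $B\subset\E$ is a subfield of dimension $n-2$;
\item $Z$ is a model of $\E$ over $B$ which is a Del Pezzo surface of degree $1$ and Picard rank $2$;
\item the field $B(\xi)$ is $g$-large for some cross-ratio $\xi$ of $Z$.
\end{itemize}
For each wall we choose a non-zero class $\gamma\in\Pic Z$ orthogonal to $K_Z$.
The \emph{sign} of a Galois invariant class $M$ on $Z^a$ is the sign in $\{-1,0,1\}$ of $M\cdot\gamma$.
It is zero if and only if $M$ is proportional to $K_Z$.
The Bertini involution of $Z$ sends $\gamma$ to $-\gamma$, and so reverses signs.

\begin{lemma}\label{l:sign}
Let $C$ be a curve fibration of $\E$ of genus at most $D$, and let $(B,Z)$ be a $g$-wall with $g\ge g(D,n)$.
Then all the classes $[y]$, for $y\in C\setminus B$, have the same sign.
\end{lemma}

\begin{proof}
If $C\supset B$, these classes are positive multiples of the class of a single pencil.
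If $C\not\supset B$ and $[y_1],[y_2]$ have different signs, then some non-zero combination of them with non-negative coefficients has sign zero.
Since $\deg_Cy_i=0$, Proposition \ref{p:height} contradicts the definition of a $g$-wall.
\end{proof}

We denote this common sign by $\sgn C$, and we say that the wall \emph{separates} $C$ and $C'$ if $\sgn C\ne\sgn C'$.

Now let $X=V\times\P^2$, with $V$ smooth and projective of dimension $n-2$.
Write $\kk(X)=\kk(V)(x_1,x_2)$, and let $C_0=\kk(V)(x_1)$, which is a curve fibration of genus $0$.
For $g$ large enough we define
\[
H_g=\{f\in\Bir_\kk(X)\mid\text{no $g$-wall separates }C_0\text{ and }f^*C_0\}.
\]
Not being separated by any $g$-wall is an equivalence relation on the curve fibrations of genus $0$, and it is invariant under $\Bir_\kk(X)$.
So $H_g$ is a subgroup.
It contains the stabilizer of $C_0$, and $H_g\subset H_{g+1}$.

\begin{proposition}\label{p:proper}
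For each $g$ there is an involution in $\Bir_\kk(X)\setminus H_g$.
It can be defined over any subfield of $\kk$ over which $V$ is defined.
\end{proposition}

\begin{proof}
Take a general line, with parameter $s$, in the space of monic polynomials of degree $8$, and let $t_1,\dots,t_8\in\kk(s)^a$ be the roots.
By Bertini's Theorem their Galois group is $S_8$.
The points $p_i=(t_i,t_i^3)$ of the cuspidal cubic are in general position, since this amounts to the non-vanishing of finitely many non-zero linear forms in the $t_i$.
The line $p_1p_i$ has slope $t_1^2+t_1t_i+t_i^2$, and the cross-ratio $\xi$ of four of these slopes is not constant.
So $\xi$, $1/(1-\xi)$ and $1-1/\xi$ are three distinct conjugates, and the smooth projective curve $R$ with function field $\kk(s,\xi)$ has degree $d\ge3$ over $\P^1$.
Let $\tilde R$ be the curve with function field $\kk(t_1,\dots,t_8)$.

Let $H$ be very ample on $V$, choose $e>0$ such that $K_V+(e-2g)H$ is ample, and substitute for $s$ the ratio $\sigma_1/\sigma_0$ of two general sections of $eH$.
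The equation $\sigma_1=s\sigma_0$ defines divisors $\Gamma\subset R\times V$ and $\tilde\Gamma\subset\tilde R\times V$.
They are general members of ample linear systems without base points, so they are smooth and connected.
Hence the Galois group over $B=\kk(V)$ is still $S_8$, the blow-up $Z$ of $\P^2_B$ at the $p_i$ has Picard rank $2$, and $\Gamma$ is a model of $B(\xi)$.

By adjunction, $K_\Gamma$ is the sum of the pull-backs of $K_V+eH$ and of a divisor on $R$ of degree $\deg K_R+d>0$.
So $K_\Gamma$ is ample, and has degree at least $2g$ on each curve through a general point.
Therefore $(B,Z)$ is a $g$-wall.
The fibration $C_0$ defines a rational pencil on $Z$, so $\sgn C_0\neq0$ by Lemma \ref{l:pencils}.
The Bertini involution of $Z$ reverses this sign, and so is not in $H_g$.
All the general choices above can be made over any infinite field.
\end{proof}

\section{Residues of bounded fibrations}\label{sec:residues}

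We now compare the generic and the special member of a family, by means of a valuation.
The aim of this section is Corollary \ref{c:bounded}: in relative dimension at least $3$, a complicated wall cannot separate the residues of two fibrations that belong to a bounded configuration.

\subsection{Valuations}

It is convenient to allow the trivial valuation, since we shall apply the same statements in both situations.

\begin{setup}\label{setup}
Let $\E$ be a function field of dimension $n$ over $\kk$, with a $g$-wall $(B,Z)$.
We consider an algebraically closed field $K\supset\kk$, a function field $\F$ of dimension $n$ over $K$, and a valuation $v$ on $\F^a$, of one of the following two kinds.
\begin{enumerate}
\item $K=\kk$, $\F=\E$, and $v$ is trivial.
\item $K=\kk(\Delta)^a$ for a smooth pointed curve $(\Delta,0)$, $\F=K(X)$ for a model $X$ of $\E$, and $v$ extends the order of vanishing along $\{0\}\times X\subset\Delta\times X$.
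\end{enumerate}
For $K\subset F\subset\F^a$ we denote by $\bar F$ the residue field of $F$.
So $\bar K=\kk$ and $\bar\F=\E$.
\end{setup}

We shall use the following standard facts.
All the fields between $K$ and $\F^a$ have the same value group.
As the residue characteristic is zero, the algebraic extensions between them are unramified.
The transcendence degree of $\bar F/\kk$ is that of $F/K$, and $[\bar F':\bar F]\le[F':F]$ for a finite extension.
The valuation is discrete or trivial on each subfield that is finitely generated over $\kk$.

If $F$ is a function field over $K$ and $v$ is not trivial, then $\bar F$ is the function field of a component of a one-parameter degeneration of $F$.
So by Lemma \ref{l:large}\ref{large:gen}, if $\bar F$ is $g$-large then $F$ is $g$-large.
Similarly, if $C$ is a curve fibration of $\F$, then $\bar C$ is a curve fibration of $\E$ of no greater genus.
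We write $\sgn C=\sgn\bar C$ when $g$ is large enough for Lemma \ref{l:sign} to apply.

Assume now that $F\subset\F$ has dimension $n-2$ and that $\bar F\subset B$, and set $L=F^a$.
Then $L\F$ is the function field of a surface over $L$, and its residue field is $B^a(Z)$.
For each $y\in L\F\setminus L$ there exist $c,\rho\in L$ such that $y'=(y-c)/\rho$ has valuation zero and a residue $\bar y'$ that is transcendental over $B^a$.
Indeed some element of $L(y)$ has a transcendental residue, and we can split it into linear factors.
We say that $y'$ is \emph{normalized}.
The function $\bar y'$ is composed with a unique pencil on $Z^a$, which we call the \emph{residue pencil} of $y$.
It only depends on the field $L(y)$.

The decomposition group of $L\F/\F$ surjects onto $\Gal(B^a/B)$.
So if a finite set of subfields $L(y)$ is stable under $\Gal(L\F/\F)$, the sum of the classes of their residue pencils is Galois invariant.

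\subsection{Bounded tuples}

A tuple $y$ of elements of $\F^a$ is \emph{$D$-bounded} over a subfield $\Lambda$ if it has at most $D$ entries, and if the affine variety over $\Lambda^a$ with generic point $y$ has degree at most $D$.
By Bézout's Theorem, the tuple remains $D$-bounded when we adjoin some of its entries to $\Lambda$.
If the variety is a curve, then its genus is at most $D^2$ and the entries have degree at most $D$ on it.

The constants $c$ and $\rho$ that normalize a bounded tuple need not be bounded.
The next proof shows that they can be chosen bounded unless the residue surface has a one-parameter group of symmetries, and that a wall has no such symmetries.

\begin{proposition}\label{p:surface}
Assume Set-Up \textup{\ref{setup}}, with $g$ large enough in terms of $D$ and $n$.
Let $F\subset\F$ be a subfield of dimension $n-2$ with $\bar F\subset B$, and write $L=F^a=\Lambda(x)^a$ with $\Lambda$ algebraically closed of dimension $n-3$.
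Let $y$ be a tuple in $L\F$ such that $(x,y)$ is $D$-bounded over $\Lambda$ and $\F\subset\Lambda(x,y)$.
Let $y_1,\dots,y_N$ be the entries of $y$ that are not in $L$.

Then all the non-zero Galois invariant classes that are non-negative combinations of the residue pencils of the $y_j$ have the same sign.
\end{proposition}

\begin{proof}
Assume not.
Then some non-zero non-negative combination of the residue pencils is proportional to $K_Z$.
Moreover two of these pencils, say those of $y_1$ and $y_2$, are distinct.
So the residues of the normalized functions $y_1',y_2'$ are algebraically independent over $B^a$.
In this proof, bounded means bounded in terms of $D$ and $n$.

We first show that the normalizing constants $(c_j,\rho_j)$ can be chosen so that $(x,y,c,\rho)$ is bounded over $\Lambda$.
If $v$ is trivial we take $c_j=0$ and $\rho_j=1$, so in Steps 1 and 2 we assume that it is not.

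For $j\ge3$ let $Q_j\in\Lambda[x,y_1,y_2,y_j]$ be the irreducible relation between these four functions.
Let $P\in\Lambda[x,y_1,y_2]$ be the product of the leading coefficients and of the discriminants of the $Q_j$ with respect to $y_j$.
These polynomials have bounded degree, and the extension $L\F/L(y_1,y_2)$ is unramified over $\{P\ne0\}\subset\A^2_L$.
Seeing them as polynomials with coefficients in $L$, we get an $L$-point
\[
q=([P],[Q_3],\dots,[Q_N])
\]
of a product $\Pi$ of projective spaces.
The group $G=\Aff_1^N$ acts on $\Pi$ by the substitutions $y_j=c_j+\rho_jy_j'$.
Let $h_0\in G(L)$ be a substitution that normalizes all the $y_j$, and let $\bar q=([\bar P],[\bar Q_3],\dots,[\bar Q_N])\in\Pi(B^a)$ be the reduction of $q\cdot h_0$.

\smallskip
\emph{Step 1: the stabilizer of $\bar q$ is finite.}
Let $U=\{\bar P\neq0\}\subset\A^2_{B^a}$, with coordinates $\bar y_1',\bar y_2'$, and let $U'$ be its normalization in $B^a(Z)$.
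Then $U'\to U$ is étale.
To see this, descend the situation to a discrete valuation ring $\Ol_0\subset L$, and let $P'$ be a primitive multiple of $P\cdot h_0$.
Our extension defines a finite normal cover of the regular scheme $\Spec\Ol_0[y_1',y_2',1/P']$, which is étale over the generic fiber.
By Abhyankar's Lemma, after a finite extension of $\Ol_0$ it is also unramified over the generic point of the special fiber.
By purity it is then étale, and $U'$ is a component of its geometric special fiber.

If the stabilizer is infinite, it contains a subgroup $H$ isomorphic to $\mathbb G_a$ or $\mathbb G_m$.
This group preserves $U$, and after an isogeny its action lifts to $U'$.
For $j\ge3$, the surface in $\A^3$ parametrized by $(\bar y_1',\bar y_2',\bar y_j')$ is a component of $\{\bar Q_j=0\}$, so it is invariant under $H$.
It is generically finite over $U$ and $H$ is connected, so $\bar y_j'\colon U'\rat\A^1$ is equivariant.
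As none of the $\bar y'_j$ is constant, $H$ acts non-trivially on $U'$.

Let $S$ be an equivariant smooth projective model of $U'$ on which all the $\bar y_j'$ are morphisms to $\P^1$.
By Lemma \ref{l:pencils}\ref{pencils:dom}, the map $S\to Z^a$ is a morphism.
So the action of the connected group $H$ descends to $Z^a$.
This is impossible, because a Del Pezzo surface of degree $1$ has finitely many automorphisms.

\smallskip
\emph{Step 2: a bounded normalization.}
By Step 1 the orbit of $\bar q$ has dimension $2N$.
So we can choose $2N$ affine coordinates $\Phi=(\Phi_1,\dots,\Phi_{2N})$ on $\Pi$, each one a ratio of two coefficients, such that the map
\[
G\rat\A^{2N},\qquad\bar h\mapsto\Phi(\bar q\cdot\bar h)
\]
is generically étale.
Pick $\kappa\in\Q^{2N}$ in the image of its étale locus, and let $\Ol$ be the valuation ring of $L$.
By Hensel's Lemma there is $h\in G(\Ol)$ such that $h_1=h_0h$ is an isolated solution of
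\[
\Phi(q\cdot h_1)=\kappa .
\]
The substitution $h_1=(c_j,\rho_j)_j$ still normalizes the $y_j$.
These equations have coefficients in $\Lambda$, and bounded degree in $x$, $c$ and $\rho$.
So $(x,y,c,\rho)$ is bounded over $\Lambda$ by Bézout's Theorem.

\smallskip
\emph{Step 3: conclusion.}
Let $y'$ be the tuple normalized by these constants, and $\F_1=\Lambda(x,y,c,\rho)$.
The tuple $(x,y,c,\rho,y')$ is bounded over $\Lambda$.
So the curve with function field $\F_1$ over $\Lambda(y_1',y_2')$ has bounded genus, and the $y_j'$ have bounded degree on it.
The same bounds hold for the curve $\bar\F_1$ over $\bar\Lambda(\bar y_1',\bar y_2')$ and for the functions $\bar y_j'$.

Since $\F\subset\F_1\subset L\F$, we have $B(Z)\subset\bar\F_1\subset B^a(Z)$.
Replacing $\bar\Lambda$ by a large finitely generated subfield, we get a finite extension $B'/B$ and a curve fibration $C$ of $B'(Z)$ of bounded genus, on which the $\bar y_j'\in B'(Z)$ have bounded degree.
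It does not contain $B'$, because it contains $\bar y_1'$ and $\bar y_2'$.
By Proposition \ref{p:height} the covering genus of $B'(\xi)$, and so that of $B(\xi)$, is bounded for each cross-ratio $\xi$.
This is a contradiction for large $g$.
\end{proof}

\begin{corollary}\label{c:bounded}
Assume Set-Up \textup{\ref{setup}}, with $g$ large enough in terms of $D$ and $n$.
Let $F\subset\F$ be a subfield of dimension at most $n-3$, and let $y$ be a $D$-bounded tuple over $F$ with $F(y)=\F$.
Then all the curve fibrations of $\F$ generated over $F$ by entries of $y$ have the same sign.
\end{corollary}

\begin{proof}
These fibrations have genus at most $D^2$, so their signs are defined.
We can generate them by algebraically independent entries, and exchange these entries one at a time.
So it is enough to compare $F'(y_i)$ and $F'(y_j)$, where $F'$ has dimension $n-2$ and is generated over $F$ by entries of $y$.

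If $\bar F'\not\subset B$, both signs are the sign of $[z]$ for any $z\in\bar F'\setminus B$.
If $\bar F'\subset B$, they are the signs of the residue pencils of $y_i$ and $y_j$.
Since $F'$ is transcendental over $F$, we can then apply Proposition \ref{p:surface}: we take for $x$ one of the independent entries that generate $F'$, and for $\Lambda$ the algebraic closure of the field generated over $F$ by the others.
\end{proof}

\section{Sarkisov links}\label{sec:links}

Here we attach a sign to each Mori fiber space over $K$, and we determine which Sarkisov links can change it.
The theorems are then proved in \S\ref{sec:proof}.
We keep Set-Up \ref{setup}, with $g$ large enough in terms of $n$ only.

\subsection{Generic fibers}

We call \emph{Mori fiber} of $\F$ a pair $(F,Y)$, where $F\subset\F$ is the function field of the base of a terminal Mori fiber space with function field $\F$, and $Y$ is its generic fiber, seen as a model of $\F$ over $F$.

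By the Sarkisov program \cite{HM}, any two such Mori fiber spaces are connected by a sequence of Sarkisov links.
In the formulation of \cite[\S\S3--4]{BLZ}, the two ends of each link are dominated by a rank $2$ fibration.
We only keep its generic fiber $T$ and the function field $F$ of its base, and we call $(F,T)$ a \emph{link}.
It has the following properties, where $(F_1,Y_1)$ and $(F_2,Y_2)$ are its \emph{ends}:
\begin{itemize}
\item $F\subset F_1\cap F_2$, and $T$ has Picard rank at most $2$;
\item there is a birational contraction from $T$ to an $F$-variety that is fibered over a model of $F_i/F$ with generic fiber $Y_i$;
\item $T^a$ is isomorphic in codimension $1$ to a terminal weak Fano variety, and is a Del Pezzo surface if $\dim T=2$ \cite[Corollary 3.6]{BLZ}.
\end{itemize}
If $\dim T=1$ the two ends are equal.
If $\dim T=2$ and the ends are distinct, then $T$ has Picard rank $2$ and the ends are given by its two extremal contractions.

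By Birkar's theorem \cite{Birkar}, the terminal weak Fano varieties of dimension at most $n$ form a bounded family.
We fix $m$ and $l$ such that on each of them $|-mK|$ defines a birational morphism onto its image, and $h^0(-mK)\le l$ (see \cite[Proposition 5.1]{BLZ}).
A \emph{frame} of a Mori fiber $(F,Y)$ is a tuple of at most $l$ ratios of sections of $-mK_Y$ that generate $\F$ over $F$.

The \emph{standard pencils} on a Del Pezzo surface $Y^a$ are the pencils of lines if $Y^a\simeq\P^2$, and the conic bundles otherwise.
A \emph{standard set} for $Y$ is a non-empty finite Galois stable set of pencils of lines in the first case, and the set of all conic bundles in the second one.

\begin{lemma}\label{l:BAB}
There exists $D$, depending only on $n$, such that:
\begin{enumerate}
\item\label{BAB:frames} The union of two frames of a Mori fiber $(F,Y)$ is $D$-bounded over $F$.
\item\label{BAB:link} For each link $(F,T)$ there is a tuple in $\F$ which is $D$-bounded over $F$, and contains generators of $F_1/F$, generators of $F_2/F$, and a common frame of both ends.
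\item\label{BAB:standard} If $\dim Y_i=2$, this tuple remains $D$-bounded after we add suitable functions in $F_i^a\F$ that define the pencils of a standard set for $Y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{BAB:frames}.
The entries are ratios of linear forms on the image of $Y$ by $|-mK_Y|$, which has bounded degree.

\ref{BAB:link}.
Sections of $-mK_T$ give sections of $-mK_{Y_i}$, by push-forward and restriction.
So the affine coordinates on the image $T'$ of $T$ by $|-mK_T|$ form a common frame, and this frame is bounded over $F$.

Let $T''$ be a $\Q$-factorial terminal weak Fano variety isomorphic to $T^a$ in codimension $1$.
The extension $F_i/F$ defines a rational contraction of $T''$, so it corresponds to a face of the Mori chamber decomposition of the movable cone.
By \cite[Proposition 2.8]{HX}, in a family of varieties of Fano type this decomposition is constant after a dominant base change.
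By Noetherian induction, the varieties $T'^a$ together with these two fibrations belong to finitely many algebraic families, depending only on $n$.
Hence the map that sends a general point of $T'$ to the Chow point of the fiber through it has a graph of bounded degree.
This map is defined over $F$, and its coordinates generate $F_i$.

\ref{BAB:standard}.
If $Y_i^a\simeq\P^2$, we use the lines through the finitely many points where two independent entries of the frame take general values in $K$.
In all cases, the pencils are defined over a finite cover of the base of the fibration in the generic member of each of the families above.
The cover and the functions defining the pencils spread out to a dense open subset of the family, after a finite base change.
We conclude again by Noetherian induction.
\end{proof}

\subsection{Links between surfaces}

Links of dimension $2$ can be arbitrarily complicated over their base, and Corollary \ref{c:bounded} does not apply to them.
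We use intersection numbers instead.

\begin{lemma}\label{l:reduction}
Let $T$ be a Del Pezzo surface with function field $\F$, over a subfield $F$ such that $\bar F\subset B$.
Let $P_i$ be standard pencils on $T^a$, with residue pencils $\bar P_i$.
Assume that $\sum a_i[\bar P_i]$ is a non-zero multiple of $K_Z$ for some $a_i>0$.
\begin{enumerate}
\item\label{red:degree} The surface $T$ has degree $1$.
\item\label{red:wall} If $T$ has Picard rank $2$ and all its conic bundles occur among the $P_i$, then $(F,T)$ is a $g$-wall of $\F$.
If moreover $v$ is trivial, then $(F,T)=(B,Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $L=F^a$.
The pencils $\bar P_i$ are rational, since the genus does not increase when we take residues.
We have $\bar P_i\cdot\bar P_j\le P_i\cdot P_j$.
Indeed, if $\bar P_i\neq\bar P_j$ and $y,z$ are normalized functions defining $P_i,P_j$, then
\[
\bar P_i\cdot\bar P_j\le[B^a(Z):B^a(\bar y,\bar z)]\le[L\F:L(y,z)]=P_i\cdot P_j .
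\]
So Lemma \ref{l:pencils}\ref{pencils:rat} gives
\[
4\Bigl(\sum a_i\Bigr)^2\le\sum a_ia_j\,\bar P_i\cdot\bar P_j\le\sum a_ia_j\,P_i\cdot P_j .
\]
For pencils of lines the last sum is at most $(\sum a_i)^2$, which is impossible.
For conic bundles it is at most $4(\sum a_i)^2/K_T^2$, by the Hodge Index Theorem.
This proves \ref{red:degree}.
It also shows that the $\bar P_i$ are conic bundles on $Z^a$, with $\bar P_i\cdot\bar P_j=P_i\cdot P_j$ for all $i,j$.

\ref{red:wall}.
Distinct conic bundles have positive intersection number, and both surfaces have the same number of conic bundles.
So $P\mapsto\bar P$ is a bijection between the conic bundles of $T^a$ and those of $Z^a$.

Let $P$ be one of them, choose $Q$ with $P\cdot Q=1$, and let $y,z$ be normalized functions defining $P$ and $Q$.
Then $L\F=L(y,z)$, and $v$ is the Gauss valuation in $y,z$ since $\bar P\ne\bar Q$.
The maps $(y,z)$ and $(\bar y,\bar z)$ present $T^a$ and $Z^a$ as blow-ups of $\P^1\times\P^1$, at points $r_1,\dots,r_7$ and $s_1,\dots,s_7$ respectively.

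We claim that the $s_a$ are the reductions of the $r_a$.
Let $R$ be the conic bundle given by the curves of bidegree $(1,1)$ through $r_a$ and $r_b$.
Then $\bar R\cdot\bar P=\bar R\cdot\bar Q=1$, so $\bar R$ consists of the curves of bidegree $(1,1)$ through two of the points $s_1,\dots,s_7$.
Choose two forms spanning $R$, with integral coefficients and linearly independent reductions.
The ratio of the reductions is not constant and is composed with $\bar R$, so the reductions span $\bar R$.
They meet transversally at the two base points of $\bar R$.
By Hensel's Lemma these two points are the reductions of $r_a$ and $r_b$, which proves the claim.

So the seven critical values of $y$ reduce to the seven distinct critical values of $\bar y$.
In particular each cross-ratio of $Z$ is the residue $\bar\xi$ of a cross-ratio $\xi$ of $T$.

Next we show that $\bar F=B$.
There is only one Gauss valuation on $L(y)$, extending $v|_L$, for which three given points of $\P^1(L)$ have distinct reductions.
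So $v|_{L\F}$ is the only extension of $v|_L$ with the following two properties: on the base of each conic bundle it is the Gauss valuation that separates the critical values, and distinct conic bundles have algebraically independent residues.
Let $\tau\in\Gal(L/F)=\Gal(L\F/\F)$ be an element that preserves $v|_L$.
By this characterization $\tau$ preserves $v|_{L\F}$.
So it acts on $B^a(Z)$, and the action is trivial on $\E$, hence on $B$.
These elements $\tau$ induce the whole group $\Gal(B^a/\bar F)$, and we get $B=\bar F$.

Finally, choose $\xi$ such that $B(\bar\xi)$ is $g$-large.
The residue field of $F(\xi)$ is a finite extension of $B(\bar\xi)$, so $F(\xi)$ is $g$-large and $(F,T)$ is a $g$-wall.
If $v$ is trivial, then $F=B$ and the two sets of seven points are equal, so $T=Z$.
\end{proof}

\subsection{Changes of sign}

We define the \emph{sign} of a Mori fiber $(F,Y)$ of $\F$ as follows.
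\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{sign:1} If $\dim Y=1$, it is $\sgn F$.
\item\label{sign:3} If $\dim Y\ge3$, it is the sign of any curve fibration generated over $F$ by entries of a frame.
This does not depend on the choices, by Lemma \ref{l:BAB}\ref{BAB:frames} and Corollary \ref{c:bounded}.
\item\label{sign:2a} If $\dim Y=2$ and $\bar F\not\subset B$, we use the same definition.
The result is the sign of $[z]$ for any $z\in\bar F\setminus B$.
\item\label{sign:2b} If $\dim Y=2$ and $\bar F\subset B$, it is the sign of the Galois invariant class $\sum[\bar P]$, where $P$ runs over a standard set for $Y$.
\end{enumerate}
In case \ref{sign:2b}, if $Y$ has degree at least $2$, then by Lemma \ref{l:reduction}\ref{red:degree} no Galois invariant positive combination of residues of standard pencils has sign zero.
So the sign is not zero, and it does not depend on the standard set when $Y^a\simeq\P^2$.

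\begin{proposition}\label{p:change}
Let $(F,T)$ be a link with distinct ends.
\begin{enumerate}
\item\label{change:any} If the two ends have different signs, then $(F,T)$ is a $g$-wall of $\F$.
\item\label{change:trivial} If $v$ is trivial, then the two ends have different signs if and only if $(F,T)=(B,Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
First assume that $\dim T\ge3$, and take the tuple of Lemma \ref{l:BAB}\ref{BAB:link}.
By Corollary \ref{c:bounded}, all the curve fibrations generated over $F$ by its entries have the same sign.
This is the sign of the end $(F_i,Y_i)$ in cases \ref{sign:1}, \ref{sign:3} and \ref{sign:2a}.
In case \ref{sign:2b}, we apply Proposition \ref{p:surface} to the field $F_i$ and to the tuple of Lemma \ref{l:BAB}\ref{BAB:standard}, choosing $x$ and $\Lambda$ as in the proof of Corollary \ref{c:bounded}.
It shows that the sign of the end is that of $F_i(y)$, for any entry $y\notin F_i$ of the frame.
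So both ends have the same sign.

If $\dim T=2$ and $\bar F\not\subset B$, both signs are the sign of $[z]$ for any $z\in\bar F\setminus B$.

We are left with the case where $\dim T=2$ and $\bar F\subset B$.
Each end is given by a conic bundle on $T$, or by a contraction to a Del Pezzo surface of degree at least $2$.
In both cases its sign is that of a class $M_i=\sum[\bar P]$, where $P$ runs over a Galois stable set of conic bundles of $T^a$.
(If $Y_i^a\simeq\P^2$, take the lines through the blown-up points.)
These signs are not zero, by Lemma \ref{l:pencils} for a conic bundle and by Lemma \ref{l:reduction}\ref{red:degree} for a Del Pezzo surface.
Suppose that they are opposite, and let $M$ be the sum of the residue classes of all conic bundles.
For small $\varepsilon>0$, the classes $M_1+\varepsilon M$ and $M_2+\varepsilon M$ still have opposite signs, so some positive combination of them is proportional to $K_Z$.
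Now Lemma \ref{l:reduction}\ref{red:wall} gives \ref{change:any} and one implication in \ref{change:trivial}.

Conversely, if $v$ is trivial and $(F,T)=(B,Z)$, then the Bertini involution exchanges the two ends, and their non-zero signs are opposite.
\end{proof}

\begin{corollary}\label{c:lift}
Let $C,C'\subset\F$ be the function fields of the bases of two Mori fiber spaces of relative dimension $1$.
If a $g$-wall of $\E$ separates $\bar C$ and $\bar C'$, then a $g$-wall of $\F$ separates $C$ and $C'$.
\end{corollary}

\begin{proof}
Connect the two Mori fibers by a chain of links.
After erasing loops, we can assume that no Mori fiber occurs twice.
With respect to the given wall of $\E$, the sign changes along some link $(F,T)$.
By Proposition \ref{p:change}\ref{change:any} this link is a $g$-wall of $\F$.
It occurs only once in the chain, because it determines its two ends.

Now we use Set-Up \ref{setup} a second time, with ground field $K$, the wall $(F,T)$, and the trivial valuation on $\F$.
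By Proposition \ref{p:change}\ref{change:trivial} the new sign changes exactly once along the chain.
So $(F,T)$ separates $C$ and $C'$.
\end{proof}

\subsection{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorems \textup{\ref{t:main}} and \textup{\ref{t:general}}]
First assume that $\kk$ is algebraically closed and uncountable.
Let $X=V\times\P^2$, and consider the subgroups $H_g$ of \S\ref{sec:Hg}, for $g$ large enough in terms of $n$.
They are proper by Proposition \ref{p:proper}.

Let $(f_a)_{a\in A}$ be an algebraic family in $\Bir_\kk(X)$.
Choose a tuple $y$ of generators of $\kk(X)$ that contains generators of $C_0$.
The tuples $(y,f_a^*y)$ are $D$-bounded over $\kk$, for some $D$ independent of $a$.
Since $n\ge3$, we can apply Corollary \ref{c:bounded} with $F=\kk$ and the trivial valuation.
We get that for $g$ large enough in terms of $D$, all the $f_a$ are in $H_g$.

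Now we fix $g$ and show that $H_g$ is closed.
For a family $(f_a)_{a\in A}$, let $A'$ be an irreducible component of the closure of $\{a\mid f_a\in H_g\}$, and suppose that $f_{a_0}\notin H_g$ for some $a_0\in A'$.
Let $\kk'$ be an algebraic closure of $\kk(A')$.
Join $a_0$ to the tautological $\kk'$-point of $A'$ by an irreducible curve over $\kk'$, and let $(\Delta,0)$ be its normalization, with $0$ above $a_0$.
The generic point of $\Delta$ maps to the generic point of $A'$.

We are in Set-Up \ref{setup} over $\kk'$, with $K=\kk'(\Delta)^a$.
The family gives an element $f\in\Bir_K(X)$ that preserves $v|_\F$ and induces $f_{a_0}$ on the residue field.
So the residues of $C=K(V)(x_1)$ and of $f^*C$ are $C_0$ and $f_{a_0}^*C_0$, extended to $\kk'$.
These are separated by a $g$-wall.
By Corollary \ref{c:lift}, some $g$-wall $(F,T)$ of $K(X)$ separates $C$ and $f^*C$.
Pick functions $y\in C\setminus F$ and $y'\in f^*C\setminus F$.

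All these data are defined over a finitely generated $\kk$-subalgebra $R\subset K$, and we can choose $R$ so that $\Spec R$ dominates $A'$.
We specialize them at a general closed point of $\Spec R$, with image $a\in A'$.
The Galois cover of the base that splits $\Pic T^a$ remains irreducible, so we get a Del Pezzo surface of degree $1$ which still has Picard rank $2$.
It is a $g$-wall by Lemma \ref{l:large}\ref{large:open}.
The intersection numbers $[y]\cdot\gamma$ and $[y']\cdot\gamma$ are unchanged, so this wall separates $C_0$ and $f_a^*C_0$.
Therefore $f_a\notin H_g$ for all $a$ in a dense open subset of $A'$, which contradicts the choice of $A'$.
So $\{a\mid f_a\in H_g\}$ is closed.

For an arbitrary field $\kk$ of characteristic zero, we construct the groups $H_g$ over an uncountable algebraically closed extension, and intersect them with $\Bir_\kk(X)$.
Algebraic families extend to the larger field, so these intersections are closed and each family lies in one of them.
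They are proper by Proposition \ref{p:proper}.
This proves Theorem \ref{t:general}.

For Theorem \ref{t:main} we take $V=\P^{n-2}$.
The Jonquières maps form the stabilizer of $C_0$, so they belong to every $H_g$.
The maps of degree at most $d$ are parametrized by a variety \cite[Lemma 2.4]{BF}, so they lie in $H_g$ for large $g$.
We choose $g_0$ large enough for this to hold when $d=1$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{c:main}}]
A Zariski closed set is closed for the Euclidean topology, and a compact set has bounded degree \cite[\S5]{BF}.
So for $n\ge3$ the first three assertions fail by Theorem \ref{t:main}.

For $n\le2$ the group $\PGL_{n+1}(\Z)$ is generated by finitely many involutions, and is Zariski dense in $\PGL_{n+1}(\C)$, which is compactly generated.
The closure of a subgroup is a subgroup.
So the first three assertions hold for $n=1$, and also for $n=2$ by Noether's Theorem, after adding the standard quadratic involution.
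\end{proof}

\begin{remark}
Let $\kk$ be algebraically closed and uncountable, and $F=\kk(V)$.
Then $\Bir_F(\P^2)$ is a subgroup of $\Bir_\kk(V\times\P^2)$, and it is generated by involutions \cite{LS}.
For links of dimension $2$, the proof of Proposition \ref{p:change} only uses the surface $T$.
So an element of $\Bir_F(\P^2)$ lies in every $H_g$ as soon as it factors into Sarkisov links over $F$ none of which is dominated by a Del Pezzo surface of degree $1$.
Among the irreducible generators of \cite[Proposition 2.5]{LS}, only those containing a Bertini link can lie outside $H_g$.
\end{remark}

\begin{remark}
Our proof gives no explicit value for $g_0$, because it relies on the boundedness of Fano varieties.
It does not decide whether the tame group is itself closed, and it says nothing in positive characteristic.
\end{remark}

\end{document}
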